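\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathbb D}
\newcommand{\np}{\nabla^\perp}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wt}{\mathsf w}
\newcommand{\win}{\mathbf 1_{\rm win}}

\begin{document}
\title{Loss of uniqueness at protruding corners\\ in planar Euler flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct two distinct bounded-vorticity solutions of the unforced incompressible Euler equations with the same initial data, although the initial vorticity is constant near each component of the boundary. The domain is a disk with three thin plates removed. The known uniqueness theorems for such data assume that the vorticity has one sign or that no corner protrudes.
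\end{abstract}

\section{Introduction}

Consider an ideal incompressible fluid in a bounded planar container. As in \cite{E}, a corner is \emph{protruding} if the fluid occupies an angle larger than $\pi$ there. The edge of a thin plate is the extreme case, with angle $2\pi$.

In smooth domains, flows with bounded vorticity exist and are unique \cite{Y}. Existence extends to very rough domains \cite{GL}. Uniqueness for all bounded vorticities is known if no angle exceeds $\pi/2$ \cite{LMW,DT}, and for some corner-free boundaries rougher than $C^{1,1}$ \cite{AN2}. For larger angles the standard hypothesis is that the initial vorticity is \emph{constant near the boundary} (see \cite{AN1} for an exception). Under it, Lacave \cite{L} proved uniqueness for single-signed vorticity, including flow outside a plate with a suitable circulation. Lacave and Zlato\v s \cite{LZ} removed the sign condition when no corner protrudes. Han and Zlato\v s \cite{HZ1,HZ2} extended both results to large classes of simply connected domains.

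These proofs show that the nonconstant part of the vorticity never reaches the boundary. Without a sign condition, particles can reach a protruding corner in finite time \cite{LZ}. It has remained open whether uniqueness survives this. We show that it need not: in a disk with one straight and two circular plates, initial vorticity that is constant near each boundary component can have two different evolutions.

In Elling's analysis of steady potential flow \cite{E}, the velocity at a protruding corner is unbounded unless the \emph{body streamline} ends there, and potential flows have too little freedom to arrange this at every corner. Both sides of this local dichotomy, singular and regular, appear below. Since certain potential flows cannot be regular at both leading edges of the circular plates, small gusts hitting those edges control the singular part of the flow at the straight plate. That lets us stir the fluid there so as to amplify a perturbation through infinitely many scales. Conversely, at an instant when the body streamline does end at an edge, a material front can pass that edge. That lets us bring all the required vorticity in from the interior.

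Several ingredients are borrowed. Passing a signal up through infinitely many scales, and concluding by compactness, is also the plan of recent nonuniqueness results for \emph{unbounded} vorticity in the whole plane \cite{Ch,Co,HQSZ}. Stirring by commutators and by potential flows comes from control theory \cite{AS,GH}. Our amplifier is a form of the plasma echo \cite{GOM}, and the Abel equation for a gust is classical in airfoil theory \cite{KS}.

Section \ref{s:eq} fixes the setting and section \ref{s:reg} collects estimates near edges. Section \ref{s:loc} builds the amplifier, section \ref{s:con} the gusts that drive it, and section \ref{s:cas} the two solutions. In section \ref{s:glob} we follow the flow backward in time and prove the main result, Theorem \ref{main}.

\section{Equations}\label{s:eq}

We identify $\mathbb R^2$ with $\mathbb C$ and put $\np=(-\partial_y,\partial_x)$. Let $\DD$ be the unit disk and $A_0=[0,\frac12]$. Let $A_1$ be a circular arc in the upper half of $\DD$, fixed in section \ref{s:reg}, and $A_2$ its mirror image in the real axis. The fluid domain is
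\[\Omega=\DD\setminus(A_0\cup A_1\cup A_2).\]
The $A_i$ are \emph{plates} and their endpoints are \emph{edges}. Let $\HH$ be the space of $\psi\in H^1(\DD)$ that vanish on $A_0$ and are constant on each of $A_1$, $A_2$, $\partial\DD$.

\begin{definition}
A \emph{Yudovich solution} is a weakly continuous velocity $u=\np\psi$ with $\psi\in L^\infty_t\HH$, whose vorticity $\omega=\Delta\psi$ is bounded in $\Omega$, and which satisfies
\[\partial_tu+\dv(u\otimes u)+\nabla p=0\]
when tested with smooth divergence-free fields compactly supported in $\Omega$.
\end{definition}

Every initial velocity in $\np\HH$ with bounded vorticity has a global Yudovich solution. This is the existence theorem of \cite{GL}, which covers bounded simply connected domains with finitely many disjoint connected compact sets of positive capacity removed.

Define $\G f\in\HH$ by $\int\nabla\G f\cdot\nabla\phi=-\int f\phi$ for all $\phi\in\HH$, and let $G(z,y)$ be the symmetric kernel of $\G$.

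A \emph{neutral vortex} is a compactly supported radial stream function. Sums of neutral vortices with disjoint supports are steady flows. Suppose a neutral vortex rotates rigidly on a disk, its \emph{core}. Then further disjoint neutral vortices placed in the core are carried along rigidly, and the sum is again an exact solution in the plane.

\section{Regularity}\label{s:reg}

A square root map opens each edge into a straight boundary. The usual corner theory \cite{Gr} gives the first of the following bounds, and duality the others:
\begin{equation}\label{reg}
\|\G f\|_{W^{1,3}(\DD)}\le C\|f\|_2,\qquad \|\G f\|_2\le C\|f\|_1,\qquad \|\G\dv\mathbf f\|_2\le C\|\mathbf f\|_{3/2}.
\end{equation}
$G$ differs from the Dirichlet Green function by a bounded function, harmonic in each variable.

At the origin take $0<\arg z<2\pi$ and put $S_1=\im\sqrt z$, $S_2=\im z$. A bounded harmonic function vanishing on $A_0$ has an expansion $a_1S_1+a_2S_2+O(|z|^{3/2})$, which defines functionals $a_1,a_2$. For $|z|,|y|\le\rho_0$, a small constant,
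\[G(z,y)=\frac1{2\pi}\log\Big|\frac{\sqrt z-\sqrt y}{\sqrt z-\overline{\sqrt y}}\Big|+G^{\rm r},\]
where $G^{\rm r}$ is smooth in $\sqrt z,\sqrt y$ and vanishes when either is real. Hence for $|y|\le|z|/2$
\begin{equation}\label{ker}
G(z,y)=\tfrac1\pi\im(z^{-1/2})\,S_1(y)+O\big(|y|/|z|+|yz|^{1/2}\big),
\end{equation}
and each derivative costs a factor $|z|^{-1}$ or $|y|^{-1}$.

We have $a_\mu(\G f)=\int f\Psi_\mu$ for $\mu=1,2$, where $\Psi_\mu-\frac1{\mu\pi}\im z^{-\mu/2}$ is bounded. Thus $\Psi_\mu$ is a potential flow with a pole at the origin and no circulation around $A_1,A_2$. Under reflection in the real axis $\Psi_1$ is even and $\Psi_2$ is odd. For general $f\in L^3$ we define $a_1$ by the same integral. The kernel formula and H\"older's inequality give
\begin{equation}\label{edge}
|\nabla(\G f-a_1S_1)|\le C\|f\|_3\qquad\text{near the origin.}
\end{equation}

The same holds at every edge. We call the analogue of $a_1$ the \emph{edge coefficient}. For a harmonic function it equals $\lim\sqrt d\,J$, where $d$ is the distance to the edge and the \emph{jump} $J$ is the sum of the two normal derivatives into the fluid. If the edge coefficient is nonzero, then $\psi$ minus its value on the plate has one sign near the edge. The body streamline, where this difference vanishes, then stays away, and the velocity is unbounded. If the coefficient is zero, the velocity is bounded and we say the flow is \emph{attached} at the edge. This is the dichotomy of \cite{E}.

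\begin{proposition}
For a Yudovich solution, almost every trajectory stays in $\Omega$. The flow preserves area and transports $\omega$. If $\psi=\G\omega$ at one time, this holds at all times.
\end{proposition}
\begin{proof}
Away from the edges $u$ is log-Lipschitz up to each side of the boundary and tangent to it. So trajectories are unique and can reach $\partial\Omega$ only at an edge. There $|u|\le Cd^{-1/2}$, so the flux through a circle of radius $\delta$ is $O(\delta^{1/2})$, and such trajectories form a null set. The remaining ones preserve area and transport $\omega$ as in a smooth domain. Let $\phi\in\HH$ be smooth and locally constant near $\partial\Omega$. Testing with $\np\phi$ gives $\frac d{dt}\int\nabla\psi\cdot\nabla\phi=-\int\omega u\cdot\nabla\phi=-\frac d{dt}\int\omega\phi$. Such $\phi$ are dense in $\HH$.
\end{proof}

All solutions below satisfy $\psi=\G\omega$.

\begin{proposition}\label{holder}
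Let $u$ be a Yudovich solution and $\partial_tf+\dv(fu)=g$, with $\|f\|_3+\|g\|_3\le m$. Then each edge coefficient of $\G f$ has $C^{1/2}$ norm at most $Cm$ in time.
\end{proposition}
\begin{proof}
The coefficient is $\int f\Psi$ with $|\Psi|\le Cd^{-1/2}$ and $|\nabla\Psi|\le Cd^{-3/2}$. Cut off $\Psi$ at distance $\delta$ from the edge. The inner part contributes at most $Cm\delta^{5/6}$. The outer part has time derivative at most $Cm\delta^{-2/3}$. Taking $\delta=|t-t'|^{2/3}$ gives the exponent $5/9$.
\end{proof}

We now fix the geometry. Let $\G^0,\Psi^0_\mu$ refer to the domain $\DD\setminus A_0$. Choose a point $q$ in the upper half disk and a small circle $\Gamma$ through it, such that neither $\Psi^0_\mu$ has zero derivative along $\Gamma$ at $q$. Let $\xi$ be the polar angle about the center of $\Gamma$, scaled to be arc length on $\Gamma$, with $\xi(q)=0$. Put $A_1=\Gamma\cap\{|\xi|\le L\}$.

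Let $B_1$ be a slightly larger concentric disk in the upper half disk, and $B$ the union of $B_1$ and its mirror image. The \emph{base flow} $\psi^{\rm b}$ is a smooth neutral vortex compactly supported in $B_1$, with $\dot\xi=1$ on a core containing $\Gamma$ in its interior, extended oddly across the real axis. The plates lie on its streamlines. The edge $\xi=-L$ and its mirror image are the \emph{leading} edges.

For $f$ of class $C^2$ near $q,\bar q$, let $Ef$ be the function of least Dirichlet energy that vanishes on $A_0$, is constant on $\partial\DD$, and makes $f+Ef$ constant on $A_1$ and on $A_2$. Then $\Psi_\mu=(1+E)\Psi_\mu^0$ and $\G=(1+E)\G^0$. For $\tau\in C^2_c(B)$,
\begin{equation}\label{plate}
\G\Delta\tau=\tau+E\tau,\qquad E\tau(z)=\int_{A_1\cup A_2}\tau\,J(\cdot,z)\,ds,
\end{equation}
where $J(\cdot,z)$ is the jump of $G(\cdot,z)$.

\begin{proposition}\label{short}
As $L\to0$, the edge coefficients of $f+Ef$ at $\xi=\pm L$ are $\pm\sqrt{2L}\,(\partial_\xi f(q)+o(1))$, and its jump $J$ satisfies
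\[\int_{A_1}\tau J\,ds=\pi L^2\big(\partial_\xi\tau(q)\,\partial_\xi f(q)+o(1)\big).\]
This is uniform for $f,\tau$ bounded in $C^2$ near $q,\bar q$.
\end{proposition}
\begin{proof}
Comparison with a cutoff of $f(q)-f$ at scale $L$, and likewise at $\bar q$, gives $\|\nabla Ef\|_2\le CL$. Straighten $\Gamma$ by a M\"obius map and magnify by $1/L$. Modulo constants, $Ef/L$ converges to the finite-energy harmonic function outside $[-1,1]$ with boundary values $-x\,\partial_\xi f(q)$. That function is $\partial_\xi f(q)\re(\sqrt{z^2-1}-z)$. By Schauder estimates the convergence is $C^1$ up to the boundary in the Joukowsky variable. Hence $\sqrt{1-x^2}\,J(Lx)=2x\,\partial_\xi f(q)+o(1)$ uniformly. Both claims follow, the second because $\int_{A_1}J=0$.
\end{proof}

In the limit flow the body streamline meets the middle of the plate, so neither edge is attached. Let $M_{\mu i}$ be the coefficient of $\Psi_\mu$ at the leading edge of $A_i$. By symmetry
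\[M=\begin{pmatrix}m_1&m_1\\ m_2&-m_2\end{pmatrix},\]
and $m_1m_2\ne0$ for small $L$. Thus $M$ is invertible: \emph{no nonzero combination of $\Psi_1,\Psi_2$ has bounded velocity at both leading edges.} The final choice of $L$ is made in section \ref{s:glob}.

\section{Local structure of the stirred flow}\label{s:loc}

In this section we move particles in the upper half plane by the two fields $\np S_1$ and $\np S_2=(-1,0)$.

\begin{proposition}\label{stir}
There are smooth $1$-periodic functions $\beta,\gamma$, vanishing near the integers, and a smooth function $H$ on the upper half plane with the following properties. Let $\Phi_s$ be the flow of $\np H$. Let $h$ be small, $N$ an integer, and
\[z'=\beta'(s)e+h\gamma'(s)V(z)+\mathbf n(s)\quad(0\le s\le N),\qquad \nu=\textstyle\int_0^N|\mathbf n|,\]
with $e$ a constant vector.
\begin{enumerate}
\item[a.] On some annulus of closed level curves of $H$ there is an angle $\vartheta$ in which the flow is $\dot\vartheta=\varpi(H)$, with $\varpi'\neq0$.
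\item[b.] Let $e=\np S_2$ and $V=\np S_1$, and let $z(0)$ lie in a fixed compact part of the annulus. If $Nh^2=1/\delta$ and $Nh^3+\nu=o(\delta)$ as $\delta\to0$, then $z(N)=\Phi_{1/\delta}(z(0))+o(1)$. The path stays in a fixed compact subset of the upper half plane.
\item[c.] Let $|e|\le C$ and $|\nabla^mV|\le C_mR^{-1/2-m}$ within distance $cR$ of $z(0)$, with $R$ large. Then
\[|z(N)-z(0)|\le CN(h^2R^{-7}+h^3R^{-1/2})+C\nu\]
and $|z(s)-z(0)|\le C$, provided the right side above is at most $1$.
\end{enumerate}
\end{proposition}
\begin{proof}
\begin{enumerate}
\item Divide the period into intervals on which only one of $\beta,\gamma$ varies, and first let $\mathbf n=0$. If $\beta=l\varsigma$ while $\gamma$ changes by $\alpha$, then $z-\beta e$ follows $V(\cdot+l\varsigma e)$ for time $h\alpha$. Given coefficients $(\alpha_l)$ and $(\tilde\alpha_l)$, we can therefore make the period map the group commutator of the two corresponding products of flows. The total change of $\gamma$ is then zero. The period map is
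\[{\rm id}+h^2[V_1,V_2]+O(h^3),\quad V_1=\sum\alpha_lV(\cdot+l\varsigma e),\quad V_2=\sum\tilde\alpha_lV(\cdot+l\varsigma e).\]
The error also carries a factor $\|V\|_{C^3}$. Noise changes the result of one period by at most $C\int|\mathbf n|$ over that period.

\item Take for $(\alpha_l)$ a combination of second and fourth difference quotients, and for $(\tilde\alpha_l)$ a multiple of the third. In case c this gives $[V_1,V_2]=O(R^{-7})$, and summing over periods proves c.

\item In case b, the bracket is $\np H$ for a Poisson bracket $H$. Normalize the differences so that, as $\varsigma\to0$, the stream functions of $V_1,V_2$ tend to $\im f_1,\im f_2$ with $f_1'=z^{-5/2}+z^{-9/2}$ and $f_2'=z^{-7/2}$. Then, with the appropriate order in the commutator, $H$ tends locally smoothly to
\[\im\big(f_1'\overline{f_2'}\big)=(|z|^{-6}-|z|^{-8})\sin\arg z.\]
In $\{|z|>1,\ \im z>0\}$ this function is positive, tends to zero at the boundary and at infinity, and has a single critical point. Its positive level curves are closed and enclose arbitrarily large areas. The period is minus the derivative of that area with respect to the level, so it is not constant. This proves a for the limit, hence for a small fixed $\varsigma$.

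\item In case b each period is $\Phi_{h^2}$, up to errors whose sum is $O(Nh^3+\nu)$. So $H$ drifts by $O(Nh^3+\nu)$, and the error in $\vartheta$ is at most $C(1+Nh^2)$ times that.\qedhere
\end{enumerate}
\end{proof}

Put $V^*=\np(\frac1\pi\im z^{-1/2})$. By \eqref{ker}, this is the far field of vorticity close to the origin. The next proposition converts a displacement of size $\delta$ along $V^*$ into a change of order one in the strength of such a far field.

\begin{proposition}\label{amp}
There are a disk $U$ compactly contained in the annulus and numbers $x_+,x_-,\eta>0$ with $|x_+-x_-|>4\eta$ ($x_\pm$ of any sign) such that the following holds. For small $\delta$ there is a sum $\phi_\delta$ of disjoint smooth neutral vortices, supported in the concentric disk $\frac12U$, with $|\nabla^m\phi_\delta|\le C_m\delta^{2-m}$. If $|x-x_\pm|\le\eta$ and $Z(z)=\Phi_{1/\delta}(z+\delta xV^*(z))+o(1)$ uniformly on $\supp\phi_\delta$, then
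\[\Big|\int\Delta\phi_\delta\;S_1(Z)\,dz-x_\pm\Big|\le\eta/2+o(1).\]
\end{proposition}
\begin{proof}
Fix a level curve in the annulus and put $\mathbf k=\nabla(\varpi\circ H)$. A nonconstant harmonic function cannot be constant on a closed curve. So $\kappa=\mathbf k\cdot V^*$ is nonzero at some point $z_0$ of the curve, and the restriction $\mathsf s(\vartheta)$ of $S_1$ to the curve is not constant. For a radial bump $\phi\ge0$ of small radius,
\[F(\vartheta)=\int\Delta\phi(y)\,\mathsf s(\vartheta+\mathbf k(z_0)\cdot y)\,dy\]
is therefore not constant. Let $\vartheta_\pm$ be a maximum and a minimum point of $F$. Define $A\neq0$, $\vartheta_0$ and $x_\pm$ by
\[x_\pm=AF(\vartheta_\pm),\qquad\vartheta_0+\kappa x_\pm=\vartheta_\pm.\]
The map $x\mapsto AF(\vartheta_0+\kappa x)$ fixes $x_\pm$ and has zero derivative there. For small $\eta$ it sends their $\eta$-neighborhoods into their $\eta/4$-neighborhoods.

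Let $U$ be a small disk about $z_0$. The phase $\vartheta(\Phi_{1/\delta}z)$ has derivative at least $c/\delta$ along $\mathbf k(z_0)$. So there are $n_\delta\ge c(U)\delta^{-2}$ points $z_l\in\frac14U$, at mutual distance at least $\delta$, where the phase is $\vartheta_0$ modulo $2\pi$. Put
\[\phi_\delta(z)=\frac A{n_\delta}\sum_l\phi\Big(\frac{z-z_l}\delta\Big).\]
For $z=z_l+\delta y$, the point $\Phi_{1/\delta}(z+\delta xV^*(z))$ has level $H(z_l)+O(\delta)$ and angle $\vartheta_0+\mathbf k(z_l)\cdot(y+xV^*(z_l))+O(\delta)$. If $U$ is small enough, the integral is thus within $\eta/4+o(1)$ of $AF(\vartheta_0+\kappa x)$.
\end{proof}

Fix a closed rectangle $K$ in the upper half plane whose interior contains $2U$ and the paths of Proposition \ref{stir}b starting in $U$.

\section{Control of the edge}\label{s:con}

We use the parameters
\begin{gather*}
r_k=e^{-k^3},\quad t_k=2^{-k},\quad \sigma_k=r_k/r_{k-1},\quad \delta_{k-1}=t_k\sigma_k^{5/2},\\
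N_k=\lceil\sigma_k^{-19}\rceil,\quad h_k=(N_k\delta_k)^{-1/2},\quad\theta_k=\sigma_k^{200}.
\end{gather*}
For fixed $m$ we have $2^{mk}=\sigma_k^{-o(1)}$, $\sigma_{k\pm m}=\sigma_k^{1+o(1)}$ and $\sigma_k=r_k^{o(1)}$. \emph{Stage $k$} is the time interval $[t_k,2t_k]$, so stages occur in order of decreasing $k$. Its \emph{window} is $[t_k,t_k+\theta_k]$, with indicator $\win$.

Fix a large $k_0$, put $T=t_{k_0}$, and let $n>k_0$. Constants will not depend on $k_0$, $k$ or $n$. In the window of stage $k$, for $k_0<k\le n$, put
\[c_1=r_k^{3/2}h_k\gamma(s),\qquad c_2=r_k\beta(s),\qquad s=N_k(t-t_k)/\theta_k,\]
and let $c=(c_1,c_2)$ vanish at all other times. Our aim is a flow whose singular part at the origin is close to $\dot c_1S_1+\dot c_2S_2$.

The \emph{background} $\bar\psi$, with velocity $\bar u$ and vorticity $\bar\omega$, is the exact plane solution made of four parts:
\begin{enumerate}
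\item the base flow;
\item fixed smooth neutral vortices $\psi^{\rm d}$ in the cores, downstream of the plates and disjoint from them, to be chosen in section \ref{s:glob};
\item the \emph{patterns} $\bar\psi_j=r_j^2\phi_{\delta_j}(z/r_j)$ for $k_0\le j\le n$, supported in $U_j=r_jU$;
\item a \emph{gust} for each of $A_1,A_2$.
\end{enumerate}
The gust for $A_i$ is a neutral vortex centered on the circle of $A_i$, at a small fixed distance upstream of the leading edge. Label each of its concentric rings by the time $\lambda$ at which the rotation brings it to the edge. The stream function on that ring is $W_i(\lambda)$, where $W_i$ is supported in $[t_n,2T]$. We require
\begin{equation}\label{env}
|W^{(m)}(\lambda)|\le r_k^{9/10}\qquad\text{for }\lambda\le2t_k,\ k\ge k_0,\ m\le3.
\end{equation}
Write $\bar\omega_j=\Delta\bar\psi_j$, and $\bar\omega_0$ for the part of $\bar\omega$ in $B$. The field $\bar u$ is uniformly Lipschitz. On the gusts $|\nabla\bar\omega_0|\le C_m\lambda^m$ for every $m$.

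The gusts violate the slip condition on the plates. By \eqref{plate},
\[\G\bar\omega=\bar\psi+\Pi,\qquad\Pi(t,z)=\sum_i\int_0^tW_i(t-s)J_i(s,z)\,ds,\]
where $s$ is the distance from the leading edge. The function $\hat J_i=\sqrt s\,J_i$ is smooth in $s$, because only odd terms of the edge expansion contribute to the jump. Also $a_\mu(\hat J_i(0,\cdot))=M_{\mu i}$. Given $p=(p_1,p_2)$, vanishing for $t\le t_n$, put
\begin{equation}\label{abel}
W(t)=\frac1\pi\int_0^t(t-s)^{-1/2}M^{-1}\dot p(s)\,ds.
\end{equation}
The convolution of $\frac1\pi s^{-1/2}$ with $J_i$ is the smooth function $\frac1\pi\int_0^1\hat J_i(sx,z)(x-x^2)^{-1/2}dx$. One integration by parts gives
\begin{equation}\label{Pi}
\Pi=\sum_\mu\Big(p_\mu(t)P_\mu+\int_0^tR_\mu(t-s)p_\mu(s)\,ds\Big),\qquad P_\mu=S_\mu+O(|z|^{3/2}).
\end{equation}
The functions $P_\mu$ and $R_\mu(s)$ are harmonic in $\Omega$ and vanish on $A_0$. For $s\le2T$, their derivatives in $s$ and $z$ are bounded by negative powers of the distance from $z$ to $A_1\cup A_2$, apart from the usual singularities on $A_0$.

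The choice $p=\dot c$ does not suffice. We need $\dot c_1$ to be much smaller than $\dot c_2$, while the vorticity displaced by $\dot c_2P_2$ contributes to $a_1$. We cancel the linear part of this contribution.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_j=\chi(2^{100}t/t_j)$ for $j\ge k_0$. Put $\chi_0=\chi(4t/\lambda)$ on the gusts and $\chi_0=1$ elsewhere. In stage $k$ we have $\chi_j=1$ for $k_0\le j<k-100$, and $\chi_j=0$ for $j>k-100$. Define
\[\BB^0_t\varphi=\G\dv(\chi_0\varphi\np\bar\omega_0),\qquad \BB_t\varphi=\BB_t^0\varphi-\sum_{j\ge k_0}\chi_j\,\G\dv(\bar\omega_j\np\varphi).\]
Let $Z_t$ be $B$ without the gust rings of label $\lambda<2t$, and put
\[\|\varphi\|_t=\|\varphi\nabla\bar\omega_0\|_{L^2(Z_t)}+\max_{j:\ 2^{100}t<2t_j}r_j^{-1/2}\|\nabla\varphi\|_{L^2(U_j)}.\]
The sets involved are carried by $\bar u$ and shrink with time. So $\partial_t\varphi+\bar u\cdot\nabla\varphi=f$ with zero initial data implies $\|\varphi(t)\|_t\le C\int^t\|f(s)\|_s\,ds$.

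For $\mathbf f$ supported in $U_i$, the energy estimate and \eqref{ker} give
\begin{equation}\label{block}
\begin{gathered}
\|\nabla\G\dv\mathbf f\|_{L^2(U_j)}\le C\min(r_i/r_j,r_j/r_i)^{1/2}\|\mathbf f\|_2,\\
|a_1(\G\dv\mathbf f)|\le Cr_i^{-1/2}\|\mathbf f\|_2.
\end{gathered}
\end{equation}
Sources in $B$ give functions that are harmonic near the origin. Thus in stage $k$
\begin{equation}\label{Bbound}
\|\BB_t\varphi\|_t+|a_1(\BB_t\varphi)|+\sup_{|z|\le\rho_0}|\BB^0_t\varphi|\le Ck\|\varphi\|_t.
\end{equation}

\begin{proposition}\label{control}
If $k_0$ is large, then for each $n$ there are gusts satisfying \eqref{env}, also for $m=4$, and a function $\varphi^{\rm l}$ vanishing at time $t_n$, such that for $t\le T$
\begin{equation}\label{model}
\partial_t\varphi^{\rm l}+\bar u\cdot\nabla\varphi^{\rm l}=\Pi+\BB_t\varphi^{\rm l},\qquad a_1(\Pi+\BB_t\varphi^{\rm l})=\dot c_1.
\end{equation}
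In stage $k$,
\begin{equation}\label{resid}
\sup_{|z|\le\rho_0}\Big|\Pi+\BB^0_t\varphi^{\rm l}-\sum\dot c_\mu P_\mu\Big|\le Ck^2r_k(\win+\theta_k).
\end{equation}
\end{proposition}
\begin{proof}
\begin{enumerate}
\item Fix a background satisfying \eqref{env}. Define $\Pi$ by \eqref{Pi} with $p=(\dot c_1+g,\dot c_2)$, and solve \eqref{model} for $(\varphi^{\rm l},g)$ on $[t_n,2T]$. Since $a_1(P_1)=1$, the second equation expresses $g$ through $\varphi^{\rm l}$ and earlier values of $p$. So this is a linear Volterra system.

A ring of label $\lambda\ge2t$ is at distance at least $c\lambda$ from the plates, and $\nabla\bar\omega_0$ is flat in $\lambda$. Hence $P_\mu$, $\bar u\cdot\nabla P_\mu$, $R_\mu(s)$ and $\partial_sR_\mu(s)$, for $s\le t$, have bounded seminorms $\|\cdot\|_t$. By \eqref{Bbound} and $\sum kt_k<\infty$, successive approximation converges, with a uniform Gronwall constant.

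\item Write $\varphi^{\rm l}=\sum c_\mu P_\mu+\varphi'$, and integrate by parts in $\int R_\mu\dot c_\mu$. Only $c$, and not $\dot c$, then enters the equations for $(\varphi',g)$. Therefore, in stage $k$,
\[\|\varphi'\|_t\le Ck\int^t|c|\le Ckr_k\theta_k,\qquad|g|\le Ck(|c|+kr_k\theta_k).\]
Inserting these bounds gives \eqref{resid}.

\item Use coordinates on $B$ that rotate with the cores. In them the background is steady, so $\partial_t$ commutes with the transport operator. The part $\frac1{2\pi}\log|z-y|$ of $G$ is invariant under the rotation. The rest is harmonic, and is evaluated only at distance at least $ct$ from $A_1\cup A_2$. So the $m$-th time derivatives of $\BB_t$, $P_\mu$ and $R_\mu$ obey the previous bounds with an extra factor $C_mt^{-C_m}$. Differentiating the system, we find inductively that in stage $k$
\[|p^{(m)}|\le C_m2^{C_mk}r_k(N_k/\theta_k)^{m+1}=r_k^{1-o(1)}.\]

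\item Define new gusts by \eqref{abel}, multiplied by a cutoff that is $1$ on $[0,T]$ and $0$ near $2T$. For large $k_0$ they satisfy \eqref{env} for $m\le4$. For fixed $n$, each successive approximation depends continuously on the given $W\in C^3$, and the convergence is uniform. We thus have a continuous compact map of the closed convex set \eqref{env} into itself. Schauder's theorem gives a fixed point, and for it \eqref{Pi} is the true plate field on $[0,T]$.\qedhere
\end{enumerate}
\end{proof}

\section{The cascade}\label{s:cas}

Fix $n$, the gusts of Proposition \ref{control}, and a sign $\pm$. At time $t_n$ take the background vorticity, but move pattern $n$ by the flow of $V^*$ for time $\delta_nx_\pm$, in the variable $z/r_n$. Let $u$ be any Yudovich solution with these data. Write $\omega=\omega_0+\sum_{j\geq k_0}\omega_j$ for the transported pieces.

\begin{proposition}\label{cascade}
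Let $k_0$ be large and $k_0<k\le n$. After the window of stage $k$, $\omega_k$ is supported in $r_kK$, each $\omega_j$ with $k_0\le j<k$ is supported in $U_j$, and
\[\Big|r_k^{-5/2}\int\omega_kS_1-x_\pm\Big|\le\eta.\]
\end{proposition}
\begin{proof}
Put $w_j=\omega_j-\bar\omega_j$ and
\[v=u-\bar u=\np\psi',\qquad\psi'=\Pi+\G w_0+\sum_{j\ge k_0}\G w_j.\]
Let $X,\bar X$ be the flows of $u,\bar u$ from time $t_n$, and let $D_j=\sup|X-\bar X|$ over $\supp\bar\omega_j$. Let $\partial_t\varphi+\bar u\cdot\nabla\varphi=\psi'$ with $\varphi(t_n)=0$, and put $\mathcal E=\|\varphi-\varphi^{\rm l}\|_t$. In stage $k$ write $\sigma=\sigma_k$ and
\begin{gather*}
\alpha_k=r_k^{3/2}\sigma,\qquad\varepsilon_k=(r_k\sigma)^{3/2},\\
\wt_k(r)=r^{-1/2}+r_{k-100}^{-1/2},\qquad\Lambda=\max_{k_0\le j<k}\frac{D_j}{\wt_k(r_j)}.
\end{gather*}
Here $\alpha_k$ is the size of the signal and $\varepsilon_k$ the size of permitted errors.

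We use downward induction on $k$. The hypotheses at time $t_k$, true for $k=n$, are:
\begin{enumerate}
\item[(H1)] $\Lambda\le\varepsilon_k$ and $\mathcal E\le\varepsilon_k$.
\item[(H2)] In the variable $z/r_k$, $\omega_k$ is the image of $\bar\omega_k$ under an area-preserving map within $\delta_k/k$ of $z\mapsto z+\delta_kxV^*(z)$, for some $x$ with $|x-x_\pm|\le\eta$.
\end{enumerate}
During the stage we assume the following crude bounds, for $k_0\le j<k$, and improve them below.
\begin{enumerate}
\item[(B1)] $|X-\bar X|\le r_k\sigma^{-1/2}$ on $\supp\bar\omega_j$ and on the circle $r_j\partial(2U)$.
\item[(B2)] $\int_{t_n}^t\sup_{U_j}|v|\le r_k\sigma^{-20}$.
\item[(B3)] The particles of pattern $k$ lie in $r_kK$.
\end{enumerate}
They hold strictly at $t_k$, by the previous stage and (H2). Trajectories cannot cross the material circle in (B1). Hence all $\omega_i$ with $i\ge k$ stay at distance $cr_j$ from $U_j$. Put $w^{\rm in}=\sum_{i\ge k}w_i$; it is bounded and has $L^1$ norm at most $Cr_k^2$.

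\begin{enumerate}
\item \emph{Kernel bounds.} For $z\in r_iK$ and all $y$ we have $|\nabla_zG|\le C/|z-y|+C/|z|$. So $|\nabla\G w^{\rm in}|\le Cr_k$ on $r_iK$ for $i\le k$. For $k_0\le j<k$,
\[\G w_j(z)=\int\bar\omega_j(y)\,[G(z,X(y))-G(z,\bar X(y))]\,dy.\]
With $a^j=a_1(\G w_j)$, \eqref{ker} gives $|a^j|\le Cr_j^{1/2}D_j$ and, on $r_iK$,
\begin{equation}\label{three}
\begin{aligned}
|\nabla\G w_j|&\le CD_j(r_j/r_i)^{3/2}&&(r_j<r_i),\\
|\nabla(\G w_j-a^jS_1)|&\le CD_j&&(r_j>r_i),\\
|\nabla\G w_j|&\le Ck^3(D_j+r_k^{10})&&(j=i).
\end{aligned}
\end{equation}
The last line follows from the usual log-Lipschitz bound $CD_j\log(2+r_j/D_j)$.

\item \emph{Comparison with the linear model.} Each $w_j$ satisfies
\[\partial_tw_j+\dv(uw_j)=-v\cdot\nabla\bar\omega_j.\]
By (B2), $\|w_j\|_2\le Cr_k\sigma^{-20}/\delta_j\le r_k\sigma^{-23}$ for $k_0\le j<k$. Only rings with $\lambda\le t$ touch the plates. So \eqref{plate} and \eqref{reg}, applied to $1-\chi_0$ times the gusts, give $\|\Pi\|_{W^{1,3}}\le Ct^{-2}r_{k-3}^{9/10}$. Then \eqref{reg} and Gronwall's inequality yield
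\[\|w_0\|_3+\|\psi'\|_{W^{1,3}}+\|\varphi\|_{L^2(B)}\le r_k^{0.86}.\]

Now regard $w_j$ as transported by $\bar u$, with source $-\dv(\bar\omega_jv+w_jv)$. Area-preserving maps commute with $\dv$ and $\np$, so
\[w_0=\dv(\varphi\np\bar\omega_0-\mathbf f_0),\qquad w_j=-\dv(\bar\omega_j\np\varphi+\mathbf f_j).\]
Here $\mathbf f_j$ is the time integral of the push-forward of $w_jv$ by the background flow. We have
\[\|\mathbf f_0\|_{3/2}+\|(1-\chi_0)\varphi\nabla\bar\omega_0\|_2\le r_k^{1.7},\qquad\|\mathbf f_j\|_2\le Cr_k^2\sigma^{-43}.\]
For $j\le k-100$ we have $r_j\ge r_k\sigma^{-99}$, and therefore $r_j^{-1/2}\|\mathbf f_j\|_2\le r_k^{3/2}\sigma^6$. Define $\rho_1,\rho_2$ by
\[\psi^{\rm far}:=\Pi+\G w_0+\sum\chi_j\G w_j=\Pi+\BB_t\varphi+\rho_1,\qquad\psi'=\psi^{\rm far}+\rho_2.\]
By \eqref{reg} and \eqref{block},
\[\|\rho_1\|_t+|a_1(\rho_1)|+\sup_{|z|\le\rho_0}|\G w_0-\BB^0_t\varphi|\le\varepsilon_k.\]
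The term $\rho_2$ involves only $w^{\rm in}$ and the $w_j$ with $k-100\le j<k$. For the latter, $D_j\le2\Lambda r_j^{-1/2}$. The former contributes at most $Cr_k^2r_{k-100}^{-1/2}$ to the seminorm. So \eqref{three} gives $\|\rho_2\|_t\le Ck^3\Lambda+\varepsilon_k$. Subtracting \eqref{model} and using \eqref{Bbound},
\begin{equation}\label{err}
\mathcal E\le C\Big(\varepsilon_k+k^3\int_{t_k}^t\Lambda\Big),\qquad|a_1(\psi^{\rm far})-\dot c_1|\le Ck\mathcal E+\varepsilon_k.
\end{equation}

\item \emph{The velocity near the origin.} Put $f=\Pi+\G w_0-\sum\dot c_\mu P_\mu$. Then
\begin{multline*}
\psi'-\sum\dot c_\mu P_\mu-\G w^{\rm in}=(a_1(\psi^{\rm far})-\dot c_1)S_1+(f-a_1(f)S_1)\\
+\sum_{k_0\le j<k}(\G w_j-\chi_ja^jS_1).
\end{multline*}
The second term has gradient at most $C\sup|f|$, which \eqref{resid} and step 2 control. In the sum we use \eqref{three}. Note that $\wt_k(r)$ decreases, that $r^{1/2}\wt_k(r)$ increases, and that $|a^j|\le C\Lambda$ whenever $\chi_j\ne1$. We obtain, on $r_iK$ for $k_0\le i\le k$,
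\begin{multline}\label{vel}
\Big|v-\sum\dot c_\mu\np P_\mu-\np\G w^{\rm in}\Big|\\
\le Ck^4\Big(\varepsilon_k+\Lambda+\int_{t_k}^t\Lambda\Big)\wt_k(r_i)+Ck^2r_k\win.
\end{multline}
We also used $\varepsilon_k\wt_k\ge r_k\sigma^{52}$ to absorb the term $k^2r_k\theta_k$.

\item \emph{The window.} By (B1), $\Lambda\le r_k^{3/2}\sigma^{-51}$. So $v$ differs from $\sum\dot c_\mu\np P_\mu$ by at most $r_k\sigma^{-52}$, for a time $\sigma^{200}$.

For a particle of pattern $k$, the position $X/r_k$ therefore solves the equation of Proposition \ref{stir}b with $\nu\le\sigma^{100}$. Also $N_kh_k^3=\sigma^{23/4+o(1)}=o(\delta_k)$. The map $\Phi_{1/\delta_k}$ has Lipschitz constant $O(1/\delta_k)$. So (H2) and Proposition \ref{amp} show that, at the end of the window,
\begin{equation}\label{out}
x(t):=r_k^{-5/2}\int\omega_kS_1\quad\text{satisfies}\quad|x(t)-x_\pm|\le\eta/2+o(1).
\end{equation}

For a particle in (B1), let $y_0$ be its background position at time $t_k$. We apply Proposition \ref{stir}c to $(X-\bar X)/r_k$ with
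\[e=\np P_2(y_0),\qquad V=r_k^{1/2}\np P_1(y_0+r_k\,\cdot),\qquad R=r_j/r_k\ge1/\sigma.\]
Since $|\bar X-y_0|\le C\theta_kr_j$ and $|\nabla^2P_2|\le Cr_j^{-1/2}$, freezing the coefficients adds noise $O(N_k(\theta_k+r_k^{1/2}))$. So again $\nu\le\sigma^{100}$. Throughout the window $X-\bar X$ changes by $O(r_k)$. Its net change is at most
\[Cr_k\big(\delta_k^{-1}(R^{-7}+h_kR^{-1/2})+\sigma^{100}\big)\le\varepsilon_k\wt_k(r_j).\]
Thus $\Lambda+\int_{t_k}^t\Lambda\le3\varepsilon_k$ at the end of the window. The integral in (B2) increases by $O(N_kr_k)$.

\item \emph{After the window.} Now $\dot c=0$. On $U_j$, $j<k$, the field $\np\G w^{\rm in}$ has two parts. The patterns $i>k$ contribute at most $Cr_{k+1}^2/r_j\le\varepsilon_kr_j^{-1/2}$. Pattern $k$ contributes at most $Cr_k^{5/2}r_j^{-3/2}\le C\alpha_kr_j^{-1/2}$, by \eqref{ker} and (B3). Since $\bar u$ is Lipschitz and $k^4t_k\to0$, \eqref{vel} and Gronwall's inequality give
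\[\Lambda\le Ct_k\alpha_k.\]
In particular $|v|\le Cr_k$ on every $r_iK$, $i\le k$. Hence the particles of pattern $k$ move by $O(t_kr_k)$, and \eqref{out} persists. Together with step 4 this improves (B1)--(B3), so they hold throughout the stage. This proves the claim for stage $k$.

On $U_{k-1}$, \eqref{ker} and \eqref{vel} now give
\[v=\alpha_kr_{k-1}^{-1/2}\big(x(t)V^*(z/r_{k-1})+O(k^4t_k)\big).\]
We have $t_k\alpha_kr_{k-1}^{-3/2}=\delta_{k-1}$ and $\varepsilon_k=t_k\alpha_k\sigma^{1/2-o(1)}$. Integrating in time gives (H2) for $k-1$, with $x$ the time average of $x(t)$. Finally $\Lambda,\mathcal E\le\alpha_k$ at time $2t_k$, and $\alpha_k\wt_k\le\varepsilon_{k-1}\wt_{k-1}$. This gives (H1) for $k-1$.\qedhere
\end{enumerate}
\end{proof}

\begin{proposition}\label{two}
For large $k_0$ there are two Yudovich solutions $u^\pm$ on $[0,T]$ that agree at time $0$ and differ at arbitrarily small positive times. Their initial stream function is the sum of $\psi^{\rm b}$, $\psi^{\rm d}$, gusts satisfying \eqref{env}, and all patterns $j\ge k_0$.
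\end{proposition}
\begin{proof}
Extend the solutions above to $[0,t_n]$ as constants in time. Their vorticities are uniformly bounded and weakly equicontinuous. Along a subsequence $n\to\infty$ the gusts converge in $C^3$ and, since $\G$ is compact, the velocities converge in $C([0,T];L^2)$. The limits $u^\pm$ are Yudovich solutions. The data for the two signs differ only on a set of area $O(r_n^2)$, so the limits have the same initial value.

Let $\zeta$ be a cutoff in the upper half plane, equal to $1$ on $K$. After the window of stage $k$, the integral $r_k^{-5/2}\int\omega\,\zeta(z/r_k)S_1$ is within $\eta+O(\sigma_k^2)$ of $x_\pm$, by Proposition \ref{cascade}. This passes to the limit, and $|x_+-x_-|>4\eta$.
\end{proof}

\section{Global structure of the flow}\label{s:glob}

In Proposition \ref{two} the patterns accumulate at the origin, and the gusts may touch the leading edges. We now choose $\psi^{\rm d}$ so that the backward evolution removes all of this from the boundary. The mechanism is that a front of particles can pass an edge at an instant when the flow is attached there.

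\begin{proposition}\label{back}
We can choose $L$, $\psi^{\rm d}$ and $S>0$ so that the following holds for all large $k_0$. For every backward Yudovich solution from the data of Proposition \ref{two}, the vorticity at time $-S$ is constant near each component of $\partial\Omega$.
\end{proposition}
\begin{proof}
Replace $u(t)$ by $-u(-t)$ and $\xi$ by $-\xi$. Time then runs forward, the base flow is again $\dot\xi=1$, and $\psi^{\rm d}$ lies upstream. Let $u^{\rm b},\omega^{\rm b}$ denote the reversed base flow. We choose, in this order, a small length $b$, then $L\ll b$, then a small amplitude $\epsilon$, and finally $k_0$. Put $S=5.5\,b$.
\begin{enumerate}
\item \emph{The vortices.} Let $\tau_0(\rho)$ be smooth, constant near $0$, and zero for $\rho\ge4$. On $[\frac12,2]$ let it equal $5+\log\rho-\frac29\rho^2$, which has constant Laplacian. Let $\tau_0'<0$ on $(\frac32,4)$. Put
\[g_0(s)=\tau_0\big(\sqrt{1+(5-s)^2}\big).\]
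Then $g_0'$ changes sign in $(3.6,4.2)$ and again in $(4.8,5.2)$. Choose a compact interval $I\subset(0,3)$ on which $g_0'>0$ and $0<g_0<1$. Then
\begin{equation}\label{cross}
|g_0(s)-g_0(s_*)|\ge c|s-s_*|\qquad(s_*\in I,\ 0\le s\le5.5).
\end{equation}
Let $\tau_1$ be a bump supported at radii $\rho>2$, such that the derivative of the corresponding function $g_1$ takes both signs in $I$.

Let $q'$ be a point at distance $b$ from $\Gamma$ with $\xi(q')=-5b$. Let $\tau=\pm b\,\tau_0(|z-q'|/b)$, extended oddly across the real axis. Let $\tilde\tau=b\,\tau_1(|z-q'|/b)$, in $B_1$ only. We take
\[\psi^{\rm d}=\epsilon\tau+\epsilon^{7/4}\tilde\tau.\]

\item \emph{Linear response.} Let $w,\tilde w$ solve
\[\partial_tw+u^{\rm b}\cdot\nabla w+\np\G w\cdot\nabla\omega^{\rm b}=0\]
with initial values $\Delta\tau$ and $\Delta\tilde\tau$. Each is the sum of the rigidly rotating vortex and a smooth part on $\supp\nabla\omega^{\rm b}$. By \eqref{plate} and Proposition \ref{short}, the rotating vortex induces a velocity $O(L^2)$ on that set. So the second part is $O(bL^2)$ in $L^2$ for $t\le S$, with a constant independent of $b$.

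At time $t=bs$, the derivative $\partial_\xi\tau(q)$ tends to $\mp g_0'(s)$ as $b\to0$, and similarly for $\tilde\tau$. Proposition \ref{short} now gives the following, with errors $o(1)$ that are small when $b$, and then $L$, are small:
\begin{enumerate}
\item each edge coefficient of $\G w$ on $A_1,A_2$ is a nonzero multiple of $g_0'(s)+o(1)$;
\item $a_2(\G w)=\kappa L^2(g_0'(s)+o(1))$, where $\kappa>0$ for the right sign of $\tau$;
\item $a_1(\G\tilde w)=\tilde\kappa L^2(g_1'(s)+o(1))$, where $\tilde\kappa\neq0$.
\end{enumerate}
Moreover $a_1(\G w)=0$ exactly, since $w$ is odd. Fix $b$ and $L$; constants may now depend on them.

\item \emph{Instants of attachment.} Put $w^\epsilon=\epsilon w+\epsilon^{7/4}\tilde w$ and $f=\omega-\omega^{\rm b}-w^\epsilon$. Then
\[\partial_tf+\dv(fu)=-\np\G f\cdot\nabla\omega^{\rm b}-(u-u^{\rm b})\cdot\nabla w^\epsilon.\]
Initially $f$ consists of the patterns and gusts, so $\|f\|_3\le\epsilon^2$ for large $k_0$. By \eqref{reg} and Gronwall's inequality, $\|f\|_3\le C\epsilon^2$ on $[0,S]$. We apply Proposition \ref{holder} to $f$, and with velocity $u^{\rm b}$ to $w$ and $\tilde w$. The edge coefficients of $\psi$ on $A_1,A_2$ are $O(\epsilon)$ in $C^{1/2}$, while $a_1(\psi)$ is $O(\epsilon^{7/4})$ in $C^{1/2}$.

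For small $\epsilon$ these coefficients inherit the sign changes in (a) and (c). So the flow is attached
\begin{itemize}
\item at the origin, at some time $t_*\in bI$;
\item at the upstream edge of $A_1$, at some time $t_-\in(3.6b,4.2b)$;
\item at the downstream edge of $A_1$, at some time $t_+\in(4.8b,5.2b)$.
\end{itemize}
The same holds for $A_2$.

\item \emph{The straight plate.} Let $Y(t)=\int_0^ta_2(\G w)$. By \eqref{edge}, near the origin
\[u=a_1\np S_1-\epsilon\dot Y\,(1,0)+O(\epsilon|z|^{1/2}+\epsilon^{7/4}).\]
So the pattern particles stay within $C\epsilon$ of the origin. Consider the front
\[\re z=F(t):=\epsilon\big(Y(t_*)-Y(t)+\eta'(t-t_*)\big).\]
By (b) and \eqref{cross}, for a small fix $\eta'>0$ we have $|F|\ge c\epsilon|t-t_*|$, $F(0)\ge c\epsilon$ and $F(S)\le-c\epsilon$. On the front,
\[|a_1\np S_1|\le C\epsilon^{7/4}|t-t_*|^{1/2}|F|^{-1/2}\le C\epsilon^{5/4}.\]
So a pattern particle on the front has $\frac d{dt}(\re z-F)=-\eta'\epsilon+O(\epsilon^{5/4})<0$. The patterns start in $\{\re z<F\}$ and therefore remain there. At time $S$ they are at distance at least $c\epsilon$ from $A_0$. All other vorticity stays in $B$. Hence $\omega(S)=0$ near $A_0$ and near $\partial\DD$.

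\item \emph{The circular plates.} Let $a^\pm$ be the coefficients at the edges $\xi=\pm L$, and $d_\pm$ the distances to them. By \eqref{edge}, near $\Gamma$
\begin{equation}\label{near}
|u-u^{\rm b}|\le C\big(\epsilon+|a^-|d_-^{-1/2}+|a^+|d_+^{-1/2}\big).
\end{equation}
Both $d_\pm$ are at least the distance to $\Gamma$. So that distance changes by $O(\epsilon^{2/3})$ along any trajectory. Outside the $\epsilon$-neighborhoods of the edges, $u=u^{\rm b}+O(\epsilon^{1/2})$.

For $3.5b\le t\le S$ consider the front
\[\xi=-L+2L\,\frac{t-t_-}{t_+-t_-}.\]
Its speed is below $\frac12$, and it passes each edge at the instant of attachment. On it $d_\pm\ge c|t-t_\pm|$, while $|a^\pm|\le C\epsilon|t-t_\pm|^{1/2}$. So \eqref{near} gives $\dot\xi=1+O(\epsilon)$ there, and no particle can fall behind the front.

A particle close enough to $A_1$ at time $S$ is behind the front. So it was behind the front at time $3.5b$, hence upstream of the plate by a fixed distance. It has advanced by at most $2b+o(1)$ since then, and before then it followed the rigid rotation up to $o(1)$, as $\epsilon\to0$. Thus it started within $O(L)+o(1)$ of the part of $\Gamma$ that the rotation carries past $q$ during $[3.5b,5.5b]$. That part lies well inside the annulus $\frac b2<|z-q'|<2b$, where the initial vorticity is constant. Hence $\omega(S)$ is constant near $A_1$, and likewise near $A_2$.\qedhere
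\end{enumerate}
\end{proof}

Take one backward solution from Proposition \ref{back}, and continue it past time $0$ by $u^+$ and by $u^-$. Extending both by the existence theorem and shifting time, we obtain:

\begin{theorem}\label{main}
There is a domain $\Omega$, a disk with a segment and two circular arcs removed, and an initial velocity with bounded vorticity that is constant near each component of $\partial\Omega$, for which the unforced Euler equations have two distinct global Yudovich solutions. The two agree on $[0,S]$ for some $S>0$ and differ at times arbitrarily close to $S$.
\end{theorem}

\begin{remark}
Both solutions transport their vorticity by area-preserving flows and keep the same circulations. So the loss of uniqueness is not caused by vorticity shed from the edges. At the branching time $S$ the common velocity is Lipschitz on $\overline\DD$.
\end{remark}

\begin{remark}
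The initial vorticity changes sign and all six corners protrude, so the example lies outside the hypotheses of \cite{L,LZ,HZ1,HZ2}. It is also multiply connected, and the vorticity takes different constant values near different components. We use plates of zero thickness because they can sit inside a rigidly rotating flow without disturbing it. The proof does not decide the question for simply connected or Lipschitz domains, or for smooth initial vorticity.
\end{remark}

\end{document}
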